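\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Xr}{X_{\mathrm{reg}}}
\newcommand{\ddb}{i\partial\bar{\partial}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\setlist{leftmargin=*}
\numberwithin{equation}{section}

\begin{document}

\title[Singularities of the K\"ahler-Ricci flow]{Universal estimates and finiteness results for singularities of the K\"ahler-Ricci flow}
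\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first show that the Gaussian density of a finite time singularity of the K\"ahler-Ricci flow on a compact K\"ahler manifold is bounded below by a positive constant depending only on the dimension. We then deduce that close to the singular time $T$, the scalar curvature is at most $N/(T-t)$ and the full curvature tensor is at most $(T-t)^{-N}$, where $N$ again depends only on the dimension. The latter bound is false for the Riemannian Ricci flow. Finally, we show that in each dimension, the possibly singular shrinking solitons that model these singularities fall into finitely many algebraic families, and that their densities take only finitely many values. No assumption is made on the manifold, on the initial metric, or on the type of the singularity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
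Let $M$ be a compact K\"ahler manifold of complex dimension $n\geq2$. A \emph{finite time K\"ahler-Ricci flow} on $M$ is a maximal solution of
\begin{equation}\label{krf}
\partial_{t}\omega=-\Ric(\omega),\qquad t\in[0,T),
\end{equation}
with $T<\infty$. Its singularities are modelled on \emph{shrinking gradient K\"ahler-Ricci solitons}, or \emph{shrinkers}. These are triples $(X,\omega,f)$ with $\xi:=J\nabla f$ real holomorphic and
\begin{equation}\label{soliton}
\Ric(\omega)+\ddb f=\omega,\qquad R+|\partial f|^{2}=f,
\end{equation}
where $R=\tr_{\omega}\Ric(\omega)$ and the second equation normalises $f$. The \emph{density} of a shrinker is
$$\Theta(X):=\frac{1}{(2\pi)^{n}}\int_{X}e^{-f}\frac{\omega^{n}}{n!}\in(0,1].$$

More precisely, by Bamler's theory \cite{Bam2,Bam3}, the parabolic rescalings of \eqref{krf} around a point of the singular time subconverge to a shrinker, called a \emph{tangent flow}, which may have singularities. Its density is the \emph{Gaussian density} of the flow at that point. We call any shrinker obtained by blowing up \eqref{krf}, with base points that are allowed to move, a \emph{shrinker model} of the flow; see Section \ref{limits}.

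In complex dimension two, the picture is complete. The classification of non-compact shrinkers was begun by Conlon-Deruelle-Sun \cite{CDS} and concluded in \cite{BCCD,LW}, and all finite time singularities are of Type I, meaning that $|\Rm|\leq C/(T-t)$ \cite{CHM,CCHZ,XuZh}. In higher dimensions, the Type I bound fails and tangent flows can be singular \cite{LTZ}. Nevertheless, the link with algebraic geometry proposed in \cite[Section 7]{CDS} survives. Smooth shrinkers \cite{SZ} and shrinker models \cite{HZ} are quasi-projective varieties, and smooth shrinkers are K-polystable and determined by their complex structure \cite{EZ}.

These results describe one singularity at a time. Here we ask how bad a singularity can be when only the dimension is fixed. The basic constant of the theory, that of Perelman's non-collapsing theorem, depends on the initial metric, and compact K\"ahler manifolds of a given dimension do not form a bounded family. We show that the flow forgets this dependence as it approaches the singular time.

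\subsection{Main results}

\subsubsection{Non-collapsing}
Let $\cN_{x,t}(\tau)$ denote the Nash entropy at scale $\sqrt{\tau}$ based at $(x,t)$, and set
$$\ell:=\frac{n(n+1)(n+2)}{2},\qquad\kappa_{n}:=\frac{e^{-3n}}{n!\,\ell^{n}}.$$

\begin{mtheorem}[Universal non-collapsing]\label{A}
Every finite time K\"ahler-Ricci flow on a compact K\"ahler manifold $M$ of dimension $n$ satisfies
$$\liminf_{t\to T,\ \tau\to0}\ \inf_{x\in M}\cN_{x,t}(\tau)\geq\log\kappa_{n}.$$
In particular, each of its shrinker models $X$ has $\Theta(X)\geq\kappa_{n}$.
\end{mtheorem}

By \cite[Theorem 6.1]{Bam1}, every blow-up limit of such a flow, of Type I or Type II, is therefore non-collapsed at all scales with a constant depending only on $n$.

A dimensional bound on the density was known for \emph{smooth} shrinkers. It is due to Guo-Phong-Song-Sturm \cite{GPSS} in the compact case and to J.~Zhang \cite{Zha} in general. Zhang counts polynomials in $n+1$ sections of a fixed multiple of $-K_{X}$, which effective very ampleness provides. No such bound holds for singular shrinkers, as the flat cones $\C^{n}/\Gamma$ show. Thus the proof of Theorem \ref{A} has to use the smoothness of $M$, which is lost in the limit. We carry out the count on $M$ and transport the sections to a tangent flow.

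\subsubsection{Application to blow-up rates}
Our second result replaces the Type I bound in all dimensions.

\begin{mtheorem}[Universal blow-up rates]\label{B}
For each $n$ there exists $N=N(n)$ with the following property. For every finite time K\"ahler-Ricci flow on a compact K\"ahler manifold of dimension $n$, and for all $t$ sufficiently close to $T$,
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $R(\omega(t))\leq\dfrac{N}{T-t}$;
\item $(T-t)^{N}\omega(0)\leq\omega(t)\leq(T-t)^{-N}\omega(0)$;
\item $|\Rm(\omega(t))|\leq(T-t)^{-N}$.
\end{enumerate}
\end{mtheorem}

Only the time from which these estimates hold depends on the flow. Statement (c) is special to K\"ahler geometry. Indeed, Stolarski \cite{Sto} has constructed Ricci flows on a fixed closed manifold whose curvature blows up faster than any prescribed power of $(T-t)^{-1}$.

A Type I bound on the scalar curvature with a constant depending on the flow is due to Perelman in the Fano case \cite{ST}. In general it was conjectured in \cite{JST} and is the subject of recent work of Jian-Song \cite{JS}. We claim no novelty for that bound, the point of (a) being that the constant is dimensional. This is essential for (b) and (c), where the constant becomes an exponent. For smooth shrinkers, a dimensional bound on $R$ was proved by Li-Zhang \cite{LZ}, using weighted estimates for one-forms and a vanishing lemma at almost self-similar points. We follow that strategy to deduce (a) from Theorem \ref{A}.

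\subsubsection{Application to the classification of singularity models}
Our third result says that in each dimension the list of shrinker models is finite up to deformation.

\begin{mtheorem}[Finiteness of shrinker models]\label{C}
For each $n$ there exist finitely many algebraic families $\mathcal{X}_{i}\to B_{i}$ of finite type, each with a fibrewise torus action, an element $\xi_{i}$ of the Lie algebra of the torus, and a number $\Theta_{i}$, such that the following holds. Every shrinker model of every $n$-dimensional finite time K\"ahler-Ricci flow is isomorphic to a fibre of some $\mathcal{X}_{i}\to B_{i}$, with soliton vector field $\xi_{i}$ and density $\Theta_{i}$.

In particular, in each dimension, Gaussian densities take only finitely many values and tangent flows have only finitely many homeomorphism types.
\end{mtheorem}

The algebraic input here is the boundedness theorem of Xu-Zhuang for Fano cones \cite{XZ2}. Throughout, we also rely on Bamler's theory, on the structure theorem of Hallgren-Zhang \cite{HZ}, and on the transcendental base-point-free theorem of Hacon-Xie \cite{HX}. These are recalled below. The last of them can be replaced by the classical base-point-free theorem when $M$ is projective and $[\omega(0)]$ is the class of an $\R$-divisor.

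\subsection{Outline of paper}
Section \ref{prelim} contains the preliminaries. In Section \ref{count}, we express the density of a shrinker model as a weighted count of its pluri-anticanonical sections. In Section \ref{proofA}, we prove Theorem \ref{A}. The key observation is that the constant in the heat kernel upper bound depends on the flow, but its exponent does not. This gives a dimensional bound on the rate at which sections can decay along the flow. Theorem \ref{B} is proved in Section \ref{proofB} and Theorem \ref{C} in Section \ref{proofC}. These two sections are independent of each other. Section \ref{end} lists some open problems.

\section{Preliminaries}\label{prelim}

\subsection{Conventions and heat kernels}
We write $\Delta=\tr_{\omega}\ddb$, $\square=\partial_{t}-\Delta$, $dd^{c}=\ddb$, and $dV=\omega^{n}/n!$. Thus $\Delta$, $R$, and $|\partial u|^{2}$ are half of their Riemannian counterparts. After rescaling and translating time, \emph{our flow is defined on $[-1,0)$}, and we set $\omega_{*}:=\omega(-1)$. Positive constants $C$ and $c$ may depend on the flow and on auxiliary choices, but not on times or base points. Dimensional constants are written $C(n)$. Since $R\geq-C$, we have
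\begin{equation}\label{volup}
\omega(t)^{n}\leq C\omega_{*}^{n}.
\end{equation}

For $s<t$, let $d\nu_{x,t;s}=(2\pi(t-s))^{-n}e^{-b}\,dV_{\omega(s)}$ be the conjugate heat kernel based at $(x,t)$. It is a probability measure with $\frac{d}{ds}\int u\,d\nu_{x,t;s}=\int\square u\,d\nu_{x,t;s}$, and by definition $\cN_{x,t}(t-s)=\int b\,d\nu_{x,t;s}-n$. The $L^{p}(\nu_{x,t;s})$-norm of a solution of $\square u=0$ is non-increasing in $s$.

\begin{theorem}[{\cite[Sections 5, 7, and 12]{Bam1}}]\label{heat}\leavevmode
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $\cN_{x,t}(\tau)$ is non-increasing in $\tau$ and lies in $[-C,0]$.
\item $d\nu_{x,t;s}\leq C(t-s)^{-n}dV_{\omega(s)}$.
\item $\int R\,d\nu_{x,t;s}\leq n/(t-s)$.
\item If $\square u=0$ and $t-s'\geq2(t-s)$, then $\|u\|_{L^{3}(\nu_{x,t;s})}\leq\|u\|_{L^{2}(\nu_{x,t;s'})}$.
\end{enumerate}
\end{theorem}

If $t_{i}\to0$, then the measures $\nu_{x_{i},t_{i};s}$ subconverge smoothly on $M\times[-1,0)$. We call a limit $\nu=(\nu_{s})$ a \emph{point of the singular time}. Estimates for conjugate heat kernels pass to $\nu$ with $t=0$, and the Gaussian density at $\nu$ is $\Theta(\nu):=\exp\left(\lim_{\tau\to0}\cN_{\nu}(\tau)\right)$.

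\subsection{The contraction defined by the flow}\label{contraction}
The class $[\omega_{*}]-2\pi c_{1}(M)$ is nef, so the following applies.

\begin{theorem}[{\cite[Theorem 1.4]{HX}}]
There exist a compact normal K\"ahler space $(Y,\omega_{Y})$ and a surjective holomorphic map $\pi:M\to Y$ with connected fibres such that $\theta:=\pi^{*}\omega_{Y}$ represents $[\omega_{*}]-2\pi c_{1}(M)$.
\end{theorem}

Choose a volume form $\Omega$ with $\Ric(\Omega)=\omega_{*}-\theta$. Then $\omega(t)=\theta+|t|\Ric(\Omega)+\ddb\varphi$, where $\dot{\varphi}=\log(\omega^{n}/\Omega)$ and $\varphi(-1)=0$. The function $H:=|t|\dot{\varphi}+\varphi+nt$ satisfies
\begin{equation}\label{H}
\ddb H=\omega-|t|\Ric(\omega)-\theta,\qquad\square H=\tr_{\omega}\theta.
\end{equation}
It is bounded above by \eqref{volup} and below by the minimum principle. The parabolic Schwarz lemma \cite{SW} gives
\begin{equation}\label{schwarz}
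\square\log\tr_{\omega}\theta\leq C\tr_{\omega}\theta,
\end{equation}
so that $\log\tr_{\omega}\theta-CH$ is a subsolution and $\theta\leq C\omega(t)$. We identify smooth functions $\chi$ on $Y$ with their pullbacks to $M$. For any such function,
\begin{equation}\label{base}
|\partial\chi|_{\omega(t)}+|\ddb\chi|_{\omega(t)}\leq C.
\end{equation}
This allows us to localise over $Y$.

\begin{lemma}\label{local}
Let $V'\Subset V$ be open subsets of $Y$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If $\pi(x)\in V'$, then $\nu_{x,t;s}(M\setminus\pi^{-1}(V))\leq C_{q}(t-s)^{q}$ for every $q\in\mathbb{N}$.
\item Let $\sigma$ be a time-independent holomorphic tensor on $\pi^{-1}(V)$, or a tuple of such tensors, and let $\chi\in C_{c}^{\infty}(V)$. Then in the weak sense, with $C$ independent of $\sigma$,
$$\square\left(\chi^{2}|\sigma|_{\omega(t)}\right)\leq C|\sigma|_{\omega(t)}\mathbf{1}_{\supp d\chi}.$$
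\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose $V'\Subset V_{1}\Subset V$ and a smooth $\psi:Y\to[0,1]$ equal to $0$ on $V_{1}$ and to $1$ outside $V$. By \eqref{base},
$$\int\psi\,d\nu_{x,t;s}=\int_{s}^{t}\!\int\Delta\psi\,d\nu_{x,t;r}\,dr\leq C\int_{s}^{t}\nu_{x,t;r}(M\setminus\pi^{-1}(V_{1}))\,dr.$$
The result follows by induction on $q$.

(ii) The Ricci terms in $\partial_{t}|\sigma|^{2}$ and in the Bochner formula cancel, so that $\square|\sigma|^{2}=-|\nabla\sigma|^{2}$. By Cauchy-Schwarz, $u=(|\sigma|^{2}+\varepsilon)^{1/2}$ then satisfies $\square u\leq-|\partial u|^{2}/u$. Hence $\square(\chi^{2}u)\leq(4|\partial\chi|^{2}+|\Delta\chi^{2}|)u$. Now use \eqref{base} and let $\varepsilon\to0$.
\end{proof}

We call $V\subset Y$ \emph{small} if it is the intersection of $Y$ with a ball in a local embedding and $\omega_{Y}=\ddb\rho$ on $V$. In this case, $U=\pi^{-1}(V)$ has a smooth plurisubharmonic exhaustion function, and $-K_{U}$ is positive because $\Ric(e^{-\rho}\Omega)=\omega_{*}$. Takayama \cite[Theorem 1.2]{Tak} proved that if $L$ is a positive line bundle on an $n$-dimensional manifold $U$ with such an exhaustion function, then for $p>n(n+1)/2$, sections of $(n+2)(K_{U}+pL)$ embed $U$ in $\mathbb{P}^{2n+1}$. Taking $L=-K_{U}$, we obtain:

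\begin{prop}\label{embed}
If $V$ is small, then there are sections $s_{0},\ldots,s_{2n+1}$ of $-\ell K_{M}$ over $\pi^{-1}(V)$ with no common zero that define a holomorphic immersion into $\mathbb{P}^{2n+1}$.
\end{prop}

\subsection{Limit shrinkers}\label{limits}
Consider compact $n$-dimensional K\"ahler-Ricci flows on $[-T_{i},0]$ with $T_{i}\to\infty$, pointed at $(x_{i},0)$ with $\cN_{x_{i},0}(1)$ bounded below. A subsequence $\mathbb{F}$-converges, and the Nash entropies converge as well. If their limit is independent of $\tau$, then the limit flow is a metric soliton \cite[Theorems 2.10 and 2.18]{Bam3}. We call its time $-1$ slice $X$ a \emph{limit shrinker}.

A \emph{shrinker model} of our flow is a limit shrinker of rescalings $\tau_{i}^{-1}\omega(t_{i}+\tau_{i}t)$ with $t_{i}\to0$ and $\tau_{i}\to0$. For any point $\nu$ of the singular time and any $\tau_{i}\to0$, the rescalings $(\tau_{i}^{-1}\omega(\tau_{i}t),\nu_{\tau_{i}t})$ subconverge to a shrinker model of density $\Theta(\nu)$ \cite[Theorem 2.37]{Bam3}. These are the tangent flows at $\nu$.

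\begin{theorem}[{\cite{Bam2,Bam3}, \cite[Theorems A--C and Section 2]{HZ}}]\label{structure}
Let $X$ be a limit shrinker.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $X$ is a simply connected normal variety with klt singularities. It is projective over an affine variety and $-K_{X}$ is ample. Its metric regular set is its smooth locus $\Xr$, whose complement has Minkowski codimension at least four.
\item On $\Xr$, the equations \eqref{soliton} hold and $R\geq0$. The form $\omega$ has locally bounded potentials on $X$, and $f$ is continuous and proper on $X$. The field $\xi$ generates a compact torus $\T$ whose complexification acts algebraically, and $\xi$ has positive weight on every non-constant regular eigenfunction.
\item Let $\Phi_{t}$ be the flow of $\frac{1}{2}\nabla f$ at time $-\log|t|$ and let $d\nu_{X}=\Theta(X)^{-1}(2\pi)^{-n}e^{-f}dV$. The regular part of the limit flow is $\Xr\times(-\infty,0)$, with metrics $|t|\Phi_{t}^{*}\omega$ and probability measures $\Phi_{t}^{*}\nu_{X}$. On it, the metrics, complex structures, time vector fields, and conjugate heat kernels converge locally smoothly. The Nash entropies converge to $\log\Theta(X)$.
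\end{enumerate}
\end{theorem}

By the codimension bound and the inequality $|\partial f|^{2}\leq f$, there are cut-off functions
\begin{equation}\label{cutoff}
\chi_{j}\in C_{c}^{\infty}(\Xr),\qquad0\leq\chi_{j}\leq1,\qquad\chi_{j}\to1,\qquad\int|\nabla\chi_{j}|^{2}d\nu_{X}\to0.
\end{equation}
On a shrinker model, the uniform Sobolev inequality along the flow \cite{Ye} passes to the limit and gives
\begin{equation}\label{sobolev}
\|u\|^{2}_{L^{2n/(n-1)}(dV)}\leq C\int\left(|\nabla u|^{2}+Ru^{2}\right)dV\qquad\text{for all }u\in C_{c}^{\infty}(\Xr).
\end{equation}

\begin{lemma}\label{vanish}
On a limit shrinker, every smooth closed one-form $\eta\in L^{2}(\nu_{X})$ on $\Xr$ is an $L^{2}(\nu_{X})$-limit of differentials of functions in $C_{c}^{\infty}(\Xr)$.
\end{lemma}

\begin{proof}
Let $r:\tilde{X}\to X$ be a log resolution that is an isomorphism over $\Xr$, with exceptional divisors $E_{i}$. Since klt singularities are rational, the exponential sequence gives $R^{1}r_{*}\mathbb{Z}=0$, so that $H^{1}(\tilde{X},\R)=H^{1}(X,\R)=0$. In the exact sequence
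$$H^{1}(\tilde{X},\R)\to H^{1}(\Xr,\R)\to\textstyle\bigoplus_{i}\R E_{i}\to H^{2}(\tilde{X},\R),$$
the last map is injective by the negativity lemma. Hence $\eta=db$ on $\Xr$. Truncating $b$, we may assume that it is bounded, and then $d(\chi_{j}b)\to db$ by \eqref{cutoff}.
\end{proof}

\section{An algebraic formula for the density}\label{count}

Let $X$ be a shrinker model. Set $\cR_{m}:=H^{0}(X,-mK_{X})$ and $\cR:=\bigoplus_{m\geq0}\cR_{m}$. This is a finitely generated normal domain of dimension $n+1$. If $s\in\cR_{m}$ is a $\T$-eigensection with $\mathcal{L}_{\xi}s=iws$, then we define its \emph{degree} by
$$d(s):=w+nm.$$
The weight spaces of $\cR_{m}$ are finite-dimensional, and every holomorphic eigensection over $\Xr$ lies in $\cR_{m}$. Indeed, such a section extends to $X$ by normality, and both statements then follow from the coherence of direct images on $\Spec\cR_{0}$ and the positivity of the weights on $\cR_{0}$.

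The volume form $e^{-f}dV$ defines a hermitian metric $h$ on $-K_{X}$ with curvature $\omega$, for which $|s|_{h}^{2}=|s|_{\omega}^{2}e^{-mf}$. Its local weights differ from bounded potentials of $\omega$ by pluriharmonic functions on $\Xr$, hence are locally bounded on $X$ by normality. In particular, $|s|_{h}$ is locally bounded. Set $d\mu_{s}:=|s|_{h}^{2}e^{-f}dV$.

\begin{lemma}\label{laplace}
Let $s\in\cR_{m}$ be an eigensection of degree $d$. Then $d\geq0$ and $\mu_{s}$ is finite. If $\mu_{s}$ has mass one, then $\int f\,d\mu_{s}=\frac{d+n}{m+1}$, and for all $\gamma\geq0$,
\begin{equation}\label{sandwich}
e^{-\gamma\frac{d+n}{m+1}}\leq\int e^{-\gamma f}d\mu_{s}\leq\Big(1+\frac{\gamma}{m+1}\Big)^{-(d+n)}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{soliton}, we have $\Delta f-|\partial f|^{2}=n-f$. Hence $\mathcal{L}_{\frac{1}{2}\nabla f}\,\mu_{s}=(d+n-(m+1)f)\mu_{s}$. The flow of $\nabla f$ is complete on $\Xr$. Differentiating along it, we find that for every $C^{1}$ function $F$ with compact support in $[0,\infty)$,
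\begin{equation}\label{parts}
\int\big((m+1)f-d-n\big)F(f)\,d\mu_{s}=\int F'(f)|\partial f|^{2}d\mu_{s}.
\end{equation}
Letting $F$ increase to $1$ through non-increasing functions shows that $\int(1+f)\,d\mu_{s}<\infty$. Since $|\partial f|^{2}\leq f$, the identity \eqref{parts} then extends to $F(f)=e^{-\gamma f}$.

The case $\gamma=0$ gives the mean of $f$. In particular $d+n\geq0$, and applying this to the powers of $s$ gives $d\geq0$. The lower bound in \eqref{sandwich} is Jensen's inequality. Finally, \eqref{parts} shows that $\psi(\gamma):=\int e^{-\gamma f}d\mu_{s}$ satisfies $-(m+1+\gamma)\psi'\geq(d+n)\psi$, which gives the upper bound.
\end{proof}

For $m\geq1$, let $(s_{q})$ be a basis of $\cR_{m}$ of eigensections, orthonormal for the norm $\|s\|^{2}=\int d\mu_{s}$, and write $d_{q}=d(s_{q})$. It is a Hilbert basis of the holomorphic sections of finite norm. Define
$$S_{m}(\gamma):=\frac{1}{m^{n}}\sum_{q}e^{-\gamma d_{q}/m},\qquad\sum_{q}d\mu_{s_{q}}=:\Big(\frac{m}{2\pi}\Big)^{n}B_{m}\,dV.$$
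The next result extends the formulae of \cite[Section 7.1]{CDS} and \cite[Proposition 5.9]{SZ} to singular shrinker models.

\begin{prop}\label{formula}
As $m\to\infty$, we have $B_{m}\to1$ in $L^{1}(\nu_{X})$ and $S_{m}(\gamma)\to(2\pi)^{-n}\int e^{-\gamma f}dV$ for every $\gamma>0$. In particular, $S_{m}(1)\to\Theta(X)$.
\end{prop}

\begin{proof}
The quantity $m+d$ is positive on a finite set of generators of $\cR$, so the part of $\cR$ with $m+d\leq\lambda$ has dimension $O(\lambda^{n+1})$. Multiplying by the first $\lfloor\lambda\rfloor$ powers of a fixed eigensection with $m>0$, we deduce that uniformly in $m$,
\begin{equation}\label{tail}
\#\{q:m+d_{q}\leq\lambda\}\leq C\lambda^{n}.
\end{equation}
Thus $S_{m}(\gamma)$ is bounded in $m$ for each $\gamma>0$.

The function $u=|s|_{h}$ is locally bounded on $X$ and satisfies $\Delta u\geq-\frac{nm}{2}u$ weakly on $\Xr$. By \eqref{cutoff}, we may integrate by parts across the singular set. Moser iteration with \eqref{sobolev}, using $R\leq f$ and cut-off functions of $f$, gives
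$$\sup_{\{f\leq L\}}u^{2}\leq C_{L}m^{n}\int_{\{f\leq L+1\}}u^{2}dV.$$
Hence $B_{m}$ is bounded on compact subsets of $X$, uniformly in $m$. Moreover, $B_{m}\to1$ pointwise on any affine open subset of $\Xr$. This is the usual leading term of the Bergman kernel \cite{Tia}: H\"ormander's estimate holds on this Stein manifold for $(n,1)$-forms with values in $-(m+1)K_{X}$, and the resulting $L^{2}$ peak sections extend to $\Xr$.

Set $I_{m}(\gamma):=(2\pi)^{-n}\int e^{-\gamma f}B_{m}\,dV$. Summing \eqref{sandwich} over $q$, we see that for $0<\gamma'<\gamma$ and $m$ large,
\begin{equation}\label{SI}
e^{-\gamma n/m}S_{m}(\gamma)\leq I_{m}(\gamma)\leq S_{m}(\gamma').
\end{equation}
So $I_{m}(\gamma/2)$ is bounded, and the contribution of $\{f>L\}$ to $I_{m}(\gamma)$ is $O(e^{-\gamma L/2})$. By dominated convergence on $\{f\leq L\}$, we conclude that $B_{m}\to1$ in $L^{1}(e^{-\gamma f}dV)$ for every $\gamma>0$. The proposition now follows from \eqref{SI} and the continuity of $\int e^{-\gamma f}dV$ in $\gamma$.
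\end{proof}

\section{Proof of Theorem \ref{A}}\label{proofA}

Fix a point $\nu=\lim\nu_{x_{i},t_{i}}$ of the singular time, with $\pi(x_{i})\to y$. Our main task is to prove that $\Theta(\nu)\geq\kappa_{n}$. Transporting holomorphic objects to a tangent cone by means of their decay rates is an idea of Donaldson-Sun \cite{DS}, and the use of determinants goes back to P.~Li \cite{Li}.

\subsection{A lower bound for the norms of sections}
Let $V$ be a small neighbourhood of $y$ and let $\chi\in C_{c}^{\infty}(V)$ take values in $[0,1]$ and equal $1$ near $y$. By Proposition \ref{embed}, the fibre $\pi^{-1}(y)$ is covered by finitely many open sets $B\subset\{\chi=1\}$ with the following property. After reordering the sections, $|s_{0}|_{\omega_{*}}\geq c$ on $B$, and $z=(s_{1}/s_{0},\ldots,s_{n}/s_{0})$ is a coordinate system on a neighbourhood of $\overline{B}$.

Write $\omega_{j}$ and $\nu_{j}$ for the metric and the measure at time $-e^{-j}$. By Lemma \ref{local}(i), there are one such $B$, a constant $c_{0}>0$, and an infinite set $\mathcal{J}\subset\mathbb{N}$ with $\nu_{J}(B)\geq3c_{0}$ for all $J\in\mathcal{J}$.

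For $k\geq1$, set $m=k\ell$ and let $P_{k}$ be the space of homogeneous polynomials of degree $k$ in $s_{0},\ldots,s_{n}$. It is a space of sections of $-mK_{M}$ of dimension $n_{k}=\binom{n+k}{n}$. Fix a hermitian norm $\|\cdot\|$ on $P_{k}$ and define positive definite hermitian forms
$$Q_{j}(s):=\int\chi^{4}|s|^{2}_{\omega_{j}}d\nu_{j}.$$
By \eqref{volup}, we have $Q_{j}(s)\leq C_{k}\|s\|^{2}$. Set $a:=n(1+1/\ell)$, and note that $2a<3n$.

\begin{lemma}\label{lower}
For all $J\in\mathcal{J}$ and $s\in P_{k}$, we have $Q_{J}(s)\geq c_{k}e^{-amJ}\|s\|^{2}$.
\end{lemma}

\begin{proof}
Let $\|s\|=1$ and write $s=s_{0}^{k}P(z)$ on $B$, with $\deg P\leq k$. Then for all $\varepsilon>0$,
\begin{equation}\label{remez}
\vol_{\omega_{*}}\{x\in B:|P|^{2}\leq\varepsilon^{k}\}\leq C_{k}\varepsilon.
\end{equation}
Indeed, $|P(z_{0})|\geq c_{k}$ at some point $z_{0}$ of $B$. On each complex line through $z_{0}$, we can factor $P=P(z_{0})\prod_{r}(1-\zeta/\zeta_{r})$. For $\varepsilon$ small, the set in \eqref{remez} therefore meets this line inside at most $k$ discs of radius $C_{k}\sqrt{\varepsilon}$. Integrating over the lines gives \eqref{remez}.

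Take $\varepsilon=\delta e^{-nJ}$. By Theorem \ref{heat}(ii), \eqref{volup}, and \eqref{remez},
$$\nu_{J}\{x\in B:|P|^{2}\leq\varepsilon^{k}\}\leq C_{k}\delta,\qquad\nu_{J}\{\omega_{J}^{n}\leq\varepsilon\omega_{*}^{n}\}\leq C\delta.$$
Choose $\delta$, independently of $J$ and $s$, so that both are at most $c_{0}$. On the rest of $B$, which has measure at least $c_{0}$, we have
$$|s|^{2}_{\omega_{J}}=|s_{0}|^{2k}_{\omega_{*}}|P|^{2}\left(\omega_{J}^{n}/\omega_{*}^{n}\right)^{m}\geq c_{k}\varepsilon^{k+m}.$$
Since $n(k+m)=am$, the lemma follows.
\end{proof}

\subsection{Choice of a tangent flow}

\begin{lemma}\label{hyper}
Fix $k$. As $J\to\infty$ in $\mathcal{J}$, we have uniformly for $J/2\leq j<J$ and $s\in P_{k}$ that
$$Q_{j+1}(s)^{1/2}\leq\big\|\chi^{2}|s|_{\omega_{j+1}}\big\|_{L^{3}(\nu_{j+1})}\leq(1+o(1))\,Q_{j}(s)^{1/2}.$$
\end{lemma}

\begin{proof}
The first inequality is H\"older's. By Lemma \ref{local}(ii), $\square(\chi^{2}|s|)\leq C_{k}\|s\|\mathbf{1}_{\supp d\chi}$. Duhamel's formula, Theorem \ref{heat}(iv), and Lemma \ref{local}(i) then give, for every $q$,
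\begin{equation}\label{step}
\big\|\chi^{2}|s|_{\omega_{j+1}}\big\|_{L^{3}(\nu_{j+1})}\leq Q_{j}(s)^{1/2}+C_{k,q}e^{-qj}\|s\|.
\end{equation}
Take $q>am$. Iterating \eqref{step} from $j$ to $J$ and using Lemma \ref{lower}, we find that $Q_{j}(s)^{1/2}\geq c_{k}e^{-amJ/2}\|s\|$ for $J/2\leq j<J$ and $J$ large. So the last term in \eqref{step} is $o(Q_{j}(s)^{1/2})$.
\end{proof}

The mean decay rate of $P_{k}$ at the $j$-th scale is measured by
$$b_{k}(j):=\max\Big\{0,\ \frac{1}{mn_{k}}\log\frac{\det Q_{j}}{\det Q_{j+1}}\Big\}.$$
We need one sequence of scales along which this is controlled for infinitely many $k$.

\begin{lemma}\label{select}
There exist $J_{i}\to\infty$ in $\mathcal{J}$ and integers $j_{i}\in[J_{i}/2,J_{i})$ such that $\lim_{i}b_{k}(j_{i})<3n$ for infinitely many $k$.
\end{lemma}

\begin{proof}
For fixed $k$, the logarithms in the definition of $b_{k}(j)$, for $J/2\leq j<J$, are at least $-o(1)$ by Lemma \ref{hyper}. Their sum telescopes and is at most $amn_{k}J+C_{k}$ by Lemma \ref{lower}. So the average of $b_{k}(j)$ over this range is at most $2a+o(1)$.

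Let $\lambda_{J}$ be the distribution of $(b_{k}(j))_{k\geq1}$ in the compact metrisable space $[0,\infty]^{\mathbb{N}}$, where $j$ is uniformly distributed in $[J/2,J)$. Let $\lambda$ be a weak limit of the $\lambda_{J}$ along $\mathcal{J}$. Then $\int\beta_{k}\,d\lambda(\beta)\leq2a$ for each $k$, so that $\int\liminf_{k}\beta_{k}\,d\lambda\leq2a$ by Fatou's lemma. Hence some $\beta\in\supp\lambda$ has $\liminf_{k}\beta_{k}<3n$. Every neighbourhood of $\beta$ has positive $\lambda_{J}$-measure for arbitrarily large $J\in\mathcal{J}$. We can therefore choose $j_{i}$ with $b_{k}(j_{i})\to\beta_{k}$ for all $k$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{A}}
Let $X$ be a tangent flow at $\nu$ along a subsequence of the scales $\tau_{i}=e^{-j_{i}-1}$. The indices $j_{i}+1$ and $j_{i}$ correspond to the rescaled times $-1$ and $-e$.

\begin{claim}\label{transport}
If $k$ is as in Lemma \ref{select} and $m=k\ell$, then on $X$ we have $m^{n}S_{m}(1)\geq e^{-3n}n_{k}$.
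\end{claim}

\begin{proof}[Proof of Claim \ref{transport}]
For each $i$, choose a basis $(\sigma_{r})$ of $P_{k}$ that is orthonormal for $Q_{j_{i}+1}$ and orthogonal for $Q_{j_{i}}$, and write $Q_{j_{i}}(\sigma_{r})=e^{\delta_{r}}$. Then $\delta_{r}\geq-o(1)$ and $\sum_{r}\delta_{r}\leq3nmn_{k}$. So we may assume that each $\delta_{r}$ converges, and we keep the same notation for the limit. Multiply the $\sigma_{r}$ by a constant so that their pointwise norms are unchanged by the rescaling of the metric.

After rescaling, the Lipschitz constant of $\chi$ tends to zero, as does the measure of $\{\chi\neq1\}$. Thus $\chi\to1$ locally uniformly on $\Xr\times(-\infty,0)$. The $\sigma_{r}$ are holomorphic, independent of time, and locally bounded in $L^{2}$ at time $-1$. By Theorem \ref{structure}(iii), they subconverge smoothly to time-independent holomorphic sections $\sigma_{r}^{\infty}$ of $-mK_{X}$ over $\Xr$. Write
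$$\|\sigma\|_{t}^{2}:=\int|\sigma|^{2}_{|t|\Phi_{t}^{*}\omega}\,\Phi_{t}^{*}d\nu_{X}.$$
The $L^{3}$ bound of Lemma \ref{hyper} shows that no $L^{2}$ mass is lost at time $-1$, either in the singular set or at infinity. Hence the $\sigma_{r}^{\infty}$ are orthonormal for $\|\cdot\|_{-1}$. By Fatou's lemma, $\|\sigma_{r}^{\infty}\|_{-e}^{2}\leq e^{\delta_{r}}$.

The norms $\|\cdot\|_{t}$ are $\T$-invariant, and an eigensection of degree $d$ satisfies $\|\sigma\|_{t}^{2}=|t|^{d}\|\sigma\|_{-1}^{2}$. Let $c_{rq}$ be the coefficients of $\sigma_{r}^{\infty}$ in an orthonormal eigenbasis of the holomorphic sections with $\|\sigma\|_{-1}<\infty$, and let $d_{q}$ be the corresponding degrees. Then
$$\sum_{q}|c_{rq}|^{2}=1,\qquad\sum_{r}|c_{rq}|^{2}\leq1,\qquad\sum_{q}|c_{rq}|^{2}e^{d_{q}}\leq e^{\delta_{r}}.$$
By the convexity of $x^{-1/m}$ and of $e^{-x}$, we conclude that
$$m^{n}S_{m}(1)\geq\sum_{r}\sum_{q}|c_{rq}|^{2}e^{-d_{q}/m}\geq\sum_{r}e^{-\delta_{r}/m}\geq n_{k}e^{-3n}.\qedhere$$
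\end{proof}

Since $n_{k}\geq k^{n}/n!$, letting $k\to\infty$ and using Proposition \ref{formula} gives $\Theta(\nu)=\Theta(X)\geq\kappa_{n}$.

Now suppose that Theorem \ref{A} fails. Then there are $\varepsilon>0$, $t_{i}\to0$, $\tau_{i}\to0$, and $x_{i}\in M$ with $\cN_{x_{i},t_{i}}(\tau_{i})\leq\log\kappa_{n}-\varepsilon$. By monotonicity, the same bound holds for $\cN_{x_{i},t_{i}}(\tau)$, for each fixed $\tau$ and all large $i$. A subsequential limit $\nu$ of the $\nu_{x_{i},t_{i}}$ then has $\Theta(\nu)\leq e^{-\varepsilon}\kappa_{n}$, which is a contradiction. \qed

\section{Proof of Theorem \ref{B}}\label{proofB}

\subsection{A primitive of the Ricci form}
Cover $Y$ by finitely many open sets $V'$, each with $V'\Subset V''\Subset V$ for some open $V''$ and small $V$. Fix one of them. Let $\chi\in C_{c}^{\infty}(V)$ equal $1$ on $V''$, let $\omega_{Y}=\ddb\rho$ on $V$, and set
$$G:=H+\chi\rho,\qquad\theta':=\theta-\ddb(\chi\rho),\qquad p:=\tr_{\omega}\theta'.$$
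Then $\theta'$ vanishes over $V''$, and \eqref{H} becomes
\begin{equation}\label{G}
dd^{c}G=\omega-|t|\Ric(\omega)-\theta',\qquad\square G=p.
\end{equation}
Fix a base point $(x,t_{0})$ with $\pi(x)\in V'$. We write $\cN(\tau)=\cN_{x,t_{0}}(\tau)$, and $\|\cdot\|_{\tau}$ for the $L^{2}(\nu_{x,t_{0};t_{0}-\tau})$-norm at time $t_{0}-\tau$. The error terms in \eqref{G} are measured by
$$E(\tau):=\sup_{r\leq\tau}\|\theta'\|_{r}^{2}+\int_{0}^{\tau}\|\nabla p\|_{r}^{2}\,dr.$$

\begin{lemma}\label{error}
$E(\tau)\leq C\tau$.
\end{lemma}

\begin{proof}
For the first term, use $|\theta'|\leq C$ and Lemma \ref{local}(i). For the second, write $\theta'$ as the difference of the pullbacks of two K\"ahler forms on $Y$, so that $p=p_{1}-p_{2}$. Each $p_{i}$ is bounded and satisfies an inequality of the form \eqref{schwarz}. Hence $\square p_{i}\leq-c|\nabla p_{i}|^{2}+C$. Let $\psi$ be a smooth function on $Y$ that vanishes near $\overline{V'}$ and equals $1$ outside $V''$. By \eqref{base},
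$$\square(\psi^{2}p_{i})\leq-c\,\psi^{2}|\nabla p_{i}|^{2}+C.$$
Integrating against $\nu_{x,t_{0}}$ over $[t_{0}-\tau,t_{0}]$ and using Lemma \ref{local}(i) again gives the result.
\end{proof}

We study the distance from $d^{c}G$ to the exact forms,
$$D(\tau):=\inf_{b\in C^{\infty}(M)}\|d^{c}G-db\|_{\tau}.$$
Given $b$ at time $t_{0}-\tau$, extend it to later times by $\square b=0$ and set $\eta:=d^{c}G-db$. The complex structure commutes with the Hodge Laplacian, so $\eta$ solves the Hodge heat equation with source $d^{c}p$. In terms of Riemannian norms, the Bochner formula gives
\begin{equation}\label{eta}
\square|\eta|^{2}=-|\nabla\eta|^{2}+2\langle\eta,d^{c}p\rangle,\qquad\square|\eta|\leq|\nabla p|.
\end{equation}
If $E(\tau)\leq1$, then Duhamel's formula yields
\begin{equation}\label{duhamel}
|\eta|\leq u_{1}+u_{2},\qquad\|u_{2}\|_{r}\leq\sqrt{\tau}\quad\text{for }r\leq\tau,
\end{equation}
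where $\square u_{1}=0$ and $u_{1}=|\eta|$ at time $t_{0}-\tau$. In particular,
\begin{equation}\label{mono}
D(r)\leq D(\tau)+\sqrt{\tau}\qquad\text{for }r\leq\tau.
\end{equation}
At almost self-similar scales this improves, with constants that depend only on the entropy.

\begin{lemma}\label{decay}
For each $W>0$ there exists $\delta=\delta(n,W)\in(0,1)$ such that the following holds. Suppose that $|t_{0}|\leq\tau\leq\delta(1+t_{0})$ and that
$$E(\tau)\leq1,\qquad\cN(\tau/\delta)\geq-W,\qquad\cN(\delta\tau)-\cN(\tau/\delta)\leq\delta,\qquad D(\tau)\geq\sqrt{\tau}/\delta.$$
Then $D(\tau/4)\leq D(\tau)/4$.
\end{lemma}

\begin{proof}
Suppose not, and take a sequence of counterexamples, on varying manifolds, with $\delta_{i}\to0$. Move $t_{0}$ to $0$ and divide $\omega$, $G$, $\theta'$, and time by $\tau$. This leaves $E$ and $D(\tau)/\sqrt{\tau}$ unchanged, and the coefficient of $\Ric(\omega)$ in \eqref{G} is at most $2$ on the new time interval $[-1,0]$. The flows subconverge to a limit shrinker $X$.

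Let $D_{i}:=D(1)\to\infty$. Choose $\eta_{i}$ as above with $\|\eta_{i}\|_{1}\leq2D_{i}$, and set $\hat{\eta}_{i}:=\eta_{i}/D_{i}$. On compact subsets of $\Xr\times(-1,0)$, the forms $\hat{\eta}_{i}$ are bounded in $L^{2}$ by \eqref{duhamel}. They solve parabolic systems whose coefficients converge smoothly and whose sources tend to zero in $L^{2}$. By interior estimates, they subconverge to a smooth form $\eta_{\infty}$, strongly in $L^{2}_{\mathrm{loc}}$ on the slice at time $-1/4$. On this slice, $d\hat{\eta}_{i}=D_{i}^{-1}dd^{c}G\to0$ in $L^{2}_{\mathrm{loc}}$ by \eqref{G}. So $\eta_{\infty}$ is closed there, and it is square integrable by Fatou's lemma.

The slice is homothetic to $X$. By Lemma \ref{vanish}, there is $b\in C_{c}^{\infty}(\Xr)$ with $\|\eta_{\infty}-db\|_{1/4}\leq1/8$. Transplant $b$ to functions $b_{i}$ on the approximating manifolds. By \eqref{duhamel} and Theorem \ref{heat}(iv), $|\hat{\eta}_{i}|$ is bounded at time $-1/4$ by the sum of a function with $L^{3}$-norm at most $2$ and a function tending to zero in $L^{2}$. Hence no $L^{2}$ mass is lost in the limit, and $\limsup_{i}\|\hat{\eta}_{i}-db_{i}\|_{1/4}\leq1/8$. Thus $D(1/4)\leq D_{i}/4$ for large $i$, a contradiction.
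\end{proof}

\subsection{The scalar curvature}
Set $W:=1-\log\kappa_{n}$ and $\delta:=\delta(n,W)$. Both depend only on $n$. By Theorem \ref{A} and Lemma \ref{error}, there exists $\bar{\tau}>0$, depending on the flow, such that $\cN(\bar{\tau}/\delta)\geq-W$ and $E(\bar{\tau})\leq1$ whenever $t_{0}$ is close enough to $0$.

Let $\tau_{j}:=4^{j}|t_{0}|$ for $0\leq j\leq J$, where $J$ is maximal with $\tau_{J}\leq\bar{\tau}$. Set
$$L:=2+2/\delta,\qquad a_{j}:=\max\{L,\ D(\tau_{j})/\sqrt{\tau_{j}}\}.$$
By \eqref{mono}, we always have $a_{j-1}\leq3a_{j}$. If $\cN(\delta\tau_{j})-\cN(\tau_{j}/\delta)\leq\delta$, then Lemma \ref{decay} and \eqref{mono} give $a_{j-1}\leq\max\{L,a_{j}/2\}$. On $(0,\bar{\tau}/\delta]$, the function $\cN$ is monotone with values in $[-W,0]$, so this condition fails for at most $C(n)$ indices $j$. Therefore
$$a_{0}\leq C(n)\max\{L,\ 2^{-J}a_{J}\}.$$
Now $a_{J}\leq C$, because $\tau_{J}\geq\bar{\tau}/4$ and the flow is smooth on $[-1,-\bar{\tau}/4]$. Since $J\to\infty$ as $t_{0}\to0$, we conclude that for $t_{0}$ close to $0$, uniformly in $x$,
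$$D(|t_{0}|)\leq C(n)\sqrt{|t_{0}|}.$$

Choose $\eta$ on $[2t_{0},t_{0}]$ accordingly. By \eqref{duhamel}, $\|\eta\|_{r}\leq C(n)\sqrt{|t_{0}|}$ for $r\leq|t_{0}|$. Integrating the first equation in \eqref{eta} then gives
$$\int_{0}^{|t_{0}|}\|\nabla\eta\|_{r}^{2}\,dr\leq C(n)|t_{0}|.$$
We finish as in Perelman's estimate \cite{ST}. Since $\square R=|\Ric(\omega)|^{2}$ and $d\eta=dd^{c}G$, we have
$$\square(t^{2}R)=\big|\omega-|t|\Ric(\omega)\big|^{2}-n\leq C(n)\left(|\nabla\eta|^{2}+|\theta'|^{2}\right).$$
Integrating this against $\nu_{x,t_{0}}$ and using Theorem \ref{heat}(iii), we arrive at
$$t_{0}^{2}R(x,t_{0})\leq4t_{0}^{2}\int R\,d\nu_{x,t_{0};2t_{0}}+C(n)|t_{0}|\leq C(n)|t_{0}|.$$
Thus $R\leq N_{1}/|t|$ for $t$ close to $0$, with $N_{1}=N_{1}(n)$. This proves (a).

\subsection{Conclusion of the proof of Theorem \ref{B}}
Since $\partial_{t}\log\omega^{n}=-R$, part (a) gives
\begin{equation}\label{vollow}
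\omega(t)^{n}\geq c|t|^{N_{1}}\omega_{*}^{n}.
\end{equation}
We turn this into a bound on the metric by a second use of Proposition \ref{embed}.

\begin{claim}\label{metric}
$\tr_{\omega(t)}\omega_{*}\leq C\left(\omega_{*}^{n}/\omega(t)^{n}\right)^{2\ell}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{metric}]
Choose finitely many functions $\chi_{\alpha}$ with no common zero on $Y$, each compactly supported in a small set $V_{\alpha}$. Over $V_{\alpha}$, take the sections of Proposition \ref{embed} and form the tuple
$$\sigma_{\alpha}:=(s_{i}\nabla s_{j}-s_{j}\nabla s_{i})_{i<j}.$$
Its entries are holomorphic one-forms with values in $-2\ell K_{M}$, and they do not depend on the connection. If $\omega_{\alpha}$ denotes the pullback of the Fubini-Study form, then
$$|\sigma_{\alpha}|^{2}_{\omega}=\Big(\sum_{i}|s_{i}|^{2}_{\omega}\Big)^{2}\tr_{\omega}\omega_{\alpha}.$$
As $\omega_{\alpha}$ is K\"ahler, $|\sigma_{\alpha}|_{\omega}$ is uniformly comparable on $\supp\chi_{\alpha}$ to
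$$w:=(\omega^{n}/\omega_{*}^{n})^{\ell}(\tr_{\omega}\omega_{*})^{1/2}.$$
Hence $u:=\sum_{\alpha}\chi_{\alpha}^{2}|\sigma_{\alpha}|_{\omega}$ is comparable to $w$ on $M$, and $\square u\leq Cu$ by Lemma \ref{local}(ii). The maximum principle bounds $u$, and so bounds $w$.
\end{proof}

Combining Claim \ref{metric} with \eqref{vollow} and \eqref{volup}, we find that for every $t_{1}<0$,
$$\Lambda^{-1}\omega_{*}\leq\omega(t)\leq\Lambda\omega_{*}\quad\text{on }[-1,t_{1}],\qquad\text{where }\Lambda:=C|t_{1}|^{-2n\ell N_{1}}\geq1.$$
This gives (b).

For (c), we keep track of $\Lambda$ in the standard higher order estimates \cite{SW}. Let $\Psi$ be the difference of the Levi-Civita connections of $\omega(t)$ and $\omega_{*}$, so that $\bar{\nabla}\Psi=\Rm(\omega_{*})-\Rm(\omega)$. Measured with $\omega(t)$, the curvature of $\omega_{*}$ is at most $C\Lambda^{2}$, and its $\omega_{*}$-covariant derivative is at most $C\Lambda^{3}$. The usual evolution equations therefore give, on $[-1,t_{1}]$,
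\begin{align*}
\square\tr_{\omega_{*}}\omega&\leq-\Lambda^{-1}|\Psi|^{2}+C\Lambda^{2},\\
\square|\Psi|^{2}&\leq-\tfrac{1}{2}|\Rm|^{2}+C_{1}\Lambda^{4}(1+|\Psi|^{2}),\\
\square|\Rm|&\leq C(n)|\Rm|^{2}.
\end{align*}
Consequently,
$$\square\left(\frac{|\Rm|}{2C(n)}+|\Psi|^{2}+C_{1}\Lambda^{5}\tr_{\omega_{*}}\omega\right)\leq C\Lambda^{7},$$
and $|\Rm|\leq C\Lambda^{7}$ at time $t_{1}$ by the maximum principle. For $t$ close to $0$, the constants $C$ and the initial rescaling are absorbed by increasing the exponents by one. This proves Theorem \ref{B} with $N=14n\ell N_{1}+1$. \qed

\section{Proof of Theorem \ref{C}}\label{proofC}

Let $X$ be a shrinker model, so that $\Theta:=\Theta(X)\geq\kappa_{n}$. We use the notation of Section \ref{count} and write $A_{X}$ for the log discrepancy function.

\subsection{A valuative inequality}
The following is a form of K-semistability. The method, convexity of the Ding functional, is that of Berndtsson \cite{Bdt} and Berman \cite{Ber}; see \cite{EZ} for smooth shrinkers.

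\begin{prop}\label{ding}
Let $v=\operatorname{ord}_{E}$ for a prime divisor $E$ over $X$. Choose the bases $(s_{q})$ to be compatible with the filtration defined by $v$ on each weight space. Then for every $\Lambda>0$,
$$\limsup_{m\to\infty}\frac{1}{m^{n}}\sum_{q}\min\Big\{\frac{v(s_{q})}{m},\Lambda\Big\}e^{-d_{q}/m}\leq\Theta A_{X}(v).$$
\end{prop}

\begin{proof}
Write $\lambda_{q}$ for the minimum in the statement and $A=A_{X}(v)$. For each $m$, we discard all but finitely many $q$, in such a way that the discarded terms contribute at most $1$ to $\sum_{q}\int e^{-f}d\mu_{s_{q}}$. By \eqref{sandwich}, this affects neither the left-hand side above nor the convergence $B_{m}\to1$ in $L^{1}(\nu_{X})$. For $t\in\R$, set
$$u_{t}:=\frac{1}{m}\log\sum_{q}e^{tm\lambda_{q}}|s_{q}|_{h}^{2},\qquad L_{m}(t):=-\log\int e^{-\max\{u_{t},0\}}d\nu_{X}.$$

\begin{claim}\label{convex}
$L_{m}(t)\leq L_{m}(0)+At$ for all $t\geq0$.
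\end{claim}

\begin{proof}[Proof of Claim \ref{convex}]
With $t=\operatorname{Re}\zeta$, the metric $he^{-\max\{u_{t},0\}}$ has semi-positive curvature on $\Xr\times\C$. Let $\mathbb{D}$ be a disc of radius $r$ centred at $\zeta_{0}$ and let $X^{\circ}\subset\Xr$ be affine and open. The $L^{2}$ extension theorem with optimal constant \cite{GZ} gives a holomorphic function $F$ on $X^{\circ}\times\mathbb{D}$ with $F(\cdot,\zeta_{0})=1$ and
$$\frac{1}{\pi r^{2}}\int_{\mathbb{D}}\int|F|^{2}e^{-\max\{u_{t},0\}}d\nu_{X}\leq e^{-L_{m}(\operatorname{Re}\zeta_{0})}.$$
Being locally square integrable, $F$ extends to $\Xr\times\mathbb{D}$. Averaging over $\T$ preserves the inequality and makes $F$ a function of $\zeta$ alone. Jensen's inequality and the subharmonicity of $\log|F|^{2}$ now show that $L_{m}(\operatorname{Re}\zeta)$ has the sub-mean value property. Hence $L_{m}$ is convex.

Near a general point of $E=\{z=0\}$ on a resolution, the local boundedness of $h$ shows that $\nu_{X}$ has density at least $c|z|^{2A-2}$ and that $|s_{q}|_{h}^{2}\leq C_{m}|z|^{2v(s_{q})}$. So $u_{t}\leq C_{m}$ where $|z|^{2}\leq e^{-t}$, and $L_{m}(t)\leq At+C_{m}$ for $t\geq0$. The claim follows by convexity.
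\end{proof}

Let $y_{m}:=\partial_{t}u_{t}|_{t=0}$, a function with values in $[0,\Lambda]$. We have $u_{t}\geq u_{0}+ty_{m}$ by convexity, and $u_{0}\to0$ in measure because $B_{m}\to1$. Thus for fixed $t>0$, Claim \ref{convex} gives
$$1-At-o(1)\leq e^{-L_{m}(t)}\leq\int e^{-ty_{m}}d\nu_{X}+o(1)\leq1-t\int y_{m}\,d\nu_{X}+t^{2}\Lambda^{2}+o(1).$$
Letting $m\to\infty$ and then $t\to0$, we obtain $\limsup_{m}\int y_{m}\,d\nu_{X}\leq A$. On the other hand,
$$\Theta\int y_{m}\,d\nu_{X}+o(1)=\Theta\int y_{m}B_{m}\,d\nu_{X}=\frac{1}{m^{n}}\sum_{q}\lambda_{q}\int e^{-f}d\mu_{s_{q}}.$$
The lower bound in \eqref{sandwich} completes the proof.
\end{proof}

\begin{lemma}\label{izumi}
Every eigensection $s\in\cR_{k}$ satisfies $v(s)\leq2^{n+2}A_{X}(v)\,(k+d(s))$ for all valuations $v$ with a centre on $X$.
\end{lemma}

\begin{proof}
This is a bound on a log canonical threshold, so we may assume that $v$ is divisorial. We may also assume that $k+d(s)>0$, since otherwise $s$ is constant. Let $j:=\lfloor m/(2k+2d(s))\rfloor$ and $m':=m-jk\geq m/2$. On the $\T$-invariant subspace $s^{j}\cR_{m'}\subset\cR_{m}$, we have $v\geq jv(s)$. By Proposition \ref{formula},
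$$\sum_{v(s_{q})\geq jv(s)}e^{-d_{q}/m}\geq e^{-1/2}(m')^{n}S_{m'}(1)\geq\big(e^{-1/2}2^{-n}\Theta-o(1)\big)m^{n}.$$
Now apply Proposition \ref{ding} with $\Lambda$ large, and note that $2e^{1/2}<4$.
\end{proof}

\subsection{The anticanonical cone}
A \emph{Fano cone} is an affine klt variety $Z$ with an effective action of a torus such that one point $o$ lies in every orbit closure. A \emph{Reeb vector} $\zeta$ is an element of the real Lie algebra of the torus that is positive on all non-zero weights of functions. It defines a valuation $\wt_{\zeta}$. For a valuation $w$ centred at $o$, set $\widehat{\vol}(w):=A_{Z}(w)^{\dim Z}\vol(w)$, and let $\widehat{\vol}(Z)$ be the infimum over all such $w$. The infimum is attained by a torus invariant valuation \cite{Blu,XZ1}.

\begin{theorem}[{\cite[Theorem 1.4]{XZ2}}]\label{xz}
Fix the dimension and $\varepsilon>0$. There are finitely many flat families of Fano cones over bases of finite type, each with a fibrewise action of a torus, with the following property. Every pair $(Z,\zeta)$ with
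$$\widehat{\vol}(Z)\geq\varepsilon\qquad\text{and}\qquad\widehat{\vol}(Z)\geq\varepsilon\,\widehat{\vol}(\wt_{\zeta})$$
is isomorphic to a fibre of one of these families, in such a way that $\zeta$ lies in the Lie algebra of its torus.
\end{theorem}

We apply this to $Z:=\Spec\cR$ with the action of $\T^{\C}\times\C^{*}$, where the generator $\mathbf{e}$ of the second factor acts on $\cR_{m}$ with weight $m$.

The natural map $\tilde{Z}:=\Spec_{X}\bigoplus_{m}\mathcal{O}(-mK_{X})\to Z$ is proper and birational. Over $\Xr$, the variety $\tilde{Z}$ is the total space of $K_{X}$. Its tautological holomorphic volume form $\Omega_{Z}$ trivialises both $K_{\tilde{Z}}$ and $K_{Z}$, is $\T$-invariant, and has weight one under $\mathbf{e}$. A $\C^{*}$-invariant valuation $w$ with a centre on $Z$ satisfies
\begin{equation}\label{gauss}
w(s)=v(s)+mc\quad\text{for }s\in\cR_{m},\qquad A_{Z}(w)=A_{X}(v)+c,
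\end{equation}
where $c\geq0$ and $v$ is a possibly trivial valuation with a centre on $X$. When $K_{X}$ is Cartier, this is the description of invariant valuations on $X\times\C$. In general, it follows from the finite map from $\tilde{Z}$ to the total space of a Cartier multiple of $K_{X}$, which is unramified in codimension one away from the zero section. In particular, $Z$ is klt.

The vector $\zeta:=\xi+(n+1)\mathbf{e}$ acts on an eigensection with weight $m+d$. It is therefore a Reeb vector, and $A_{Z}(\wt_{\zeta})=n+1$ is its weight on $\Omega_{Z}$.

\begin{lemma}\label{volumes}
$\vol(\wt_{\zeta})\geq2^{-n-3}\kappa_{n}$ and $\widehat{\vol}(Z)\geq2^{-(n+1)(n+2)}\vol(\wt_{\zeta})$.
\end{lemma}

\begin{proof}
We have $\vol(\wt_{\zeta})=\lim_{\varepsilon\to0}\varepsilon^{n+1}\sum_{m,q}e^{-\varepsilon(m+d_{q})}$. Keeping only the terms with $\frac{1}{2\varepsilon}\leq m\leq\frac{1}{\varepsilon}$ and using Proposition \ref{formula}, we see that this is at least $e^{-1}2^{-n-1}\Theta$.

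Next, let $w$ be a torus invariant valuation centred at $o$. By Lemma \ref{izumi} and \eqref{gauss}, $w(s)\leq2^{n+2}A_{Z}(w)\wt_{\zeta}(s)$ for every eigensection $s$. The valuation ideals of $w$ are spanned by eigensections. Hence $\vol(w)\geq(2^{n+2}A_{Z}(w))^{-n-1}\vol(\wt_{\zeta})$, which is the second inequality.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{C}}
Perturb $\zeta$ to a Reeb vector that generates all of $\T^{\C}\times\C^{*}$, changing $\widehat{\vol}(\wt_{\zeta})$ by a factor of at most two. By Lemma \ref{volumes}, Theorem \ref{xz} applies with $\varepsilon=\varepsilon(n)$. Thus $Z$ is a fibre of one of finitely many families, whose torus $\mathbb{S}$ contains $\T^{\C}\times\C^{*}$.

Write $\cR=\bigoplus_{\alpha}\cR^{\alpha}$ for the weight decomposition under $\mathbb{S}$. The form $\Omega_{Z}$ is an eigenvector of $\mathbb{S}$, because the units of $\cR$ are constant. Let $\alpha_{0}$ be its weight. After stratifying the bases, we may assume that $\alpha_{0}$ and the numbers $\dim\cR^{\alpha}$ depend only on the family.

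\subsubsection*{Identification of $X$}
Let $\mathcal{C}$ be the cone of vectors $\eta$ with $\alpha(\eta)\geq0$ for all weights $\alpha$ of $\cR$. It is a strictly convex rational polyhedral cone with $\zeta$ in its interior. Each non-zero lattice point $\eta\in\mathcal{C}$ defines a divisorial valuation $\wt_{\eta}$ on $Z$, and
$$\alpha_{0}(\eta)=A_{Z}(\wt_{\eta})>0.$$
Hence $\mathcal{C}\cap\{\alpha_{0}=1\}$ is compact. Since $\mathbf{e}$ is a lattice point of this set, there are finitely many possibilities for $\mathbf{e}$ in each family. As $X$ is the $\operatorname{Proj}$ of $\cR$ for the grading defined by $\mathbf{e}$, it is a fibre of one of finitely many families with a fibrewise torus action.

\subsubsection*{Identification of $\xi$ and $\Theta$}
It remains to show that the family and $\mathbf{e}$ determine $\xi$ and $\Theta$. This is a version of the volume minimising principle of \cite{CDS}. On the affine hyperplane $\{\alpha(\mathbf{e})=1\}$, the measures
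$$m^{-n}\sum_{\alpha(\mathbf{e})=m}(\dim\cR^{\alpha})\,\delta_{\alpha/m}$$
converge vaguely to the Duistermaat-Heckman measure $\mathrm{DH}$. It is absolutely continuous, being a linear projection of the Lebesgue measure on a Newton-Okounkov convex set \cite{KK}; see also \cite[Section 4]{SZ}. It depends only on the family and on $\mathbf{e}$. By \eqref{tail}, the convergence holds against $e^{-\gamma\alpha(\xi)}$, for $\gamma>0$, times any continuous function of polynomial growth. Proposition \ref{formula} thus reads
\begin{equation}\label{DH}
\int e^{-\gamma(\alpha(\xi)+n)}d\mathrm{DH}(\alpha)=\frac{1}{(2\pi)^{n}}\int e^{-\gamma f}dV.
\end{equation}

Let $\beta$ be the barycentre of the probability measure $\Theta^{-1}e^{-\alpha(\xi)-n}d\mathrm{DH}$. We claim that $\beta=\alpha_{0}$. For a lattice point $\eta\in\mathcal{C}$, write $\wt_{\eta}$ as in \eqref{gauss}, where $v$ is now divisorial or trivial. Proposition \ref{ding} with $\Lambda\to\infty$ gives
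$$\beta(\eta)-c\leq A_{X}(v)=\alpha_{0}(\eta)-c,$$
both sides being zero if $v$ is trivial. So $\alpha_{0}-\beta\geq0$ on $\mathcal{C}$. Lemma \ref{laplace} with $m=0$ gives $\int f\,d\nu_{X}=n$, so differentiating \eqref{DH} at $\gamma=1$ yields $\beta(\xi)=0=\alpha_{0}(\xi)$. Also $\beta(\mathbf{e})=1=\alpha_{0}(\mathbf{e})$. Thus $\alpha_{0}-\beta$ vanishes at the interior point $\zeta$ of $\mathcal{C}$, and the claim follows.

Finally, let $X'$ be another shrinker model with the same family and the same $\mathbf{e}$, and with soliton vector field $\xi'$ and density $\Theta'$. By \eqref{DH} and Jensen's inequality,
$$\frac{\Theta'}{\Theta}=\int e^{-\alpha(\xi'-\xi)}\,\Theta^{-1}e^{-\alpha(\xi)-n}d\mathrm{DH}\geq e^{-\alpha_{0}(\xi'-\xi)}=1.$$
By symmetry, $\Theta'=\Theta$. Equality in Jensen's inequality then forces $\alpha(\xi'-\xi)=0$ for $\mathrm{DH}$-almost every $\alpha$, so that $\xi'=\xi$ by absolute continuity. Since the fibres of a family of finite type have finitely many homeomorphism types, the proof is complete. \qed

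\section{Concluding remarks}\label{end}

\subsection{Smooth shrinkers}
The arguments of Sections \ref{count} and \ref{proofC} also apply to any smooth complete shrinker, whether or not it is known to arise from a compact flow. There the algebraic structure is provided by \cite{SZ} and the lower bound on the density by \cite{Zha}. This bears on the fourth question of \cite[Section 7.2]{CDS}, which asks how many shrinkers with quadratic curvature decay have a given affine cone at infinity. They lie in finitely many families. We do not prove that they are finite in number.

\subsection{Open problems}
\begin{enumerate}[label=\arabic*.]
\item What is the least Gaussian density in dimension $n$? A K\"ahler-Einstein Fano manifold has density $(-K)^{n}e^{-n}/n!$, and our constant $\kappa_{n}$ is presumably far from sharp.
\item What is the best exponent in Theorem \ref{B}(c)? Our $N$ is not explicit, because Lemma \ref{decay} is proved by compactness.
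\item Does $\log\sup_{M}|\Rm|\big/\log\frac{1}{T-t}$ converge as $t\to T$? If so, does the limit take only finitely many values in each dimension?
\item Theorem \ref{A} fails on orbifolds with large isotropy groups. If a flow starts on a manifold and is continued through its singularities, do our results hold at the $k$-th singular time with constants depending only on $n$ and $k$?
\end{enumerate}

\end{document}
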